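\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,fullpage}

\newenvironment{Proof}[1][Proof.]{\par\noindent\textbf{#1}}{\nobreak\leavevmode\hfill$\Box$\par\bigskip}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Def}{Definition}
\newtheorem{Fact}{Fact}

\newcommand\IP{\mathsf{IP}}
\newcommand\Disj{\mathsf{Disj}}
\newcommand\Int{\mathsf{Int}}
\newcommand\F{\mathbb{F}_2}
\newcommand\E{\mathbb{E}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{On Entangled Arthur Merlin Games in Communication Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Arthur Merlin protocols whose two verifiers share entanglement in place of a random string, the prover being shown their measurement outcomes in place of the coins. We prove that in this model \emph{every} Boolean function on $n$-bit inputs has communication complexity $O(\log^2 n)$. With shared randomness almost all functions need $n-O(1)$ bits. First we show that, for every $f$, local measurements with no communication produce two strings of $2n+2$ bits whose inner product modulo 2 always equals $f(x,y)$. We then turn such strings, again without communication, into two sets in a universe of size $n^{O(\log n)}$ that with high probability intersect exactly when $f(x,y)=1$. Hence the entangled version of the polynomial hierarchy in communication complexity collapses to Arthur Merlin games and contains all functions, and no argument that tolerates entanglement can prove an AM lower bound above $O(\log^2 n)$. For functions in the communication version of PSPACE, quasipolynomially many EPR pairs suffice. Finally we show that Inner Product needs $\Omega(\log n)$ bits in this model.
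\end{abstract}

\section{Introduction}

Babai, Frankl and Simon \cite{BFS86} carried the polynomial hierarchy, PSPACE, and the proof systems MA and AM over to communication complexity, with polylogarithmic cost playing the role of polynomial time. In both proof systems Merlin, who sees the inputs $x$ and $y$ of Alice and Bob, tries to convince them that $f(x,y)=1$. In an MA-protocol he must speak before the coins are tossed. In an AM-protocol he sees the coins first.

This difference has turned out to be enormous. Klauck \cite{Kla03} proved an $\Omega(\sqrt n)$ lower bound for MA-protocols for Disjointness, and Aaronson and Wigderson \cite{AW09} matched it up to a logarithmic factor, also for Inner Product. In \cite{Kla11} Klauck extended such lower bounds to quantum proofs, and showed that they do not extend to AM: a partial function can have AM-complexity $O(\log n)$ and exponentially small discrepancy. He concluded that lower bounds for AM need techniques that get past this `rectangle barrier', and proposed them as a first step towards separating $\Sigma_2$ from $\Pi_2$. Such bounds were found only in 2026, by way of matrix rigidity. Kominers and Thaler \cite{KT26} proved an $\Omega(\sqrt n)$ bound for Inner Product. They, and Cao, Qi and Wang \cite{CQW26}, placed this function outside the polynomial hierarchy, and Wunderlich \cite{Wun26} extended the approach to randomized PP-protocols.

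Discrepancy and the related norm bounds remain valid when Alice and Bob share unlimited entanglement \cite{LS09}. More generally, entanglement is known not to make communication complexity trivial \cite{CDNT98}. The stronger correlations of a Popescu--Rohrlich box do make it trivial \cite{Dam05}, and this contrast has been proposed as a reason why nature is no more nonlocal than quantum mechanics \cite{BBL06}. It is therefore natural to ask what becomes of AM when the shared random string is replaced by a shared quantum state. Alice and Bob measure it, Merlin sees the outcomes, and everything else stays classical. We call this model $AM^*$.

Our main result is that communication complexity is trivial in this model. Every Boolean function has an $AM^*$-protocol of cost $O(\log^2 n)$, and even the verification is trivial: Merlin names one position, and each player checks one bit. For almost all functions the classical cost is $n-O(1)$. Thus the barrier in front of AM lower bounds is much wider than the one in \cite{Kla11}. A lower bound argument for AM-protocols that survives shared entanglement cannot prove more than $O(\log^2 n)$ for any function, explicit or not. In particular, neither the rigidity bounds above nor the counting argument survive it. The entangled versions of the questions whether co-NP is contained in AM and whether $\Sigma_2=\Pi_2$ both have the answer yes.

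The proof has two steps. In the first we show that Inner Product is complete for all functions under exact reductions that use entanglement and no communication. For every $f$, the players can obtain strings of length $2n+2$ whose inner product modulo 2 is $f(x,y)$. This uses about $4^n$ EPR pairs.

The second step reduces Inner Product to Disjointness with quasipolynomial blowup, which is impossible with shared randomness by \cite{KT26,CQW26}. We view the inner product as an integer $w$ of which only the parity matters. By counting coincidences of rare measurement outcomes, the players subtract from $w$ an even integer that agrees with it up to about $\sqrt{|w|}$. After $O(\log\log n)$ such steps the remainder is usually bounded by a constant, and a polynomial of constant degree detects its parity. We also show that for functions in the communication version of PSPACE, quasipolynomially many EPR pairs are enough for the whole protocol.

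Finally we give lower bounds for comparison. Inner Product needs $\Omega(\log n)$ bits, so our upper bound is optimal up to a square. If Merlin has to speak before the measurement, it needs $\Omega(\sqrt n)$ bits. We do not resolve the classical questions whether co-NP or QMA is contained in AM, or whether $\Sigma_2=\Pi_2$. The last section shows that even a non-explicit lower bound for $AM^*$ with perfect completeness would give a classical lower bound for Disjointness.

Several ingredients have earlier relatives. The first step is a perfect strategy for a linear system game in the sense of Cleve and Mittal \cite{CM14}, and its smallest interesting case is a variant of the Mermin--Peres magic square \cite{Mer90,Per90}. We were led to it by the small cancellation approach of Slofstra and Zhang \cite{SZ24}, which yields possibly infinite dimensional solutions of such systems. Short messages for arbitrary functions are also studied for conditional disclosure of secrets (see e.g.\ \cite{CDS26}), where the decoder may depend on the function. Devices like our first step may well occur in that literature, and we claim no priority for it in isolation. Generating squared inner products as probabilities is a standard idea \cite{Wol03,FMP12,JSWZ13}. Section 5 resembles relinearization in homomorphic encryption \cite{BV11} and Speelman's gate-by-gate nonlocal computation \cite{Spe16}. To our knowledge the reduction to Disjointness and the resulting collapse are new. All upper bounds are proved from scratch.

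\section{Definitions and Preliminaries}

Logarithms are to base 2. We write $a\cdot b$ for the inner product over $\F$ and $\ip uv$ for the real one. For $a,b\in\{0,1\}^m$ let $\IP_m(a,b)=a\cdot b$. Let $\Int_m(a,b)=1$ iff $a_i=b_i=1$ for some $i$, and let $\Disj_m=1-\Int_m$.

\subsection{Arthur Merlin Protocols with Entanglement}

\begin{Def}
In an $AM^*$-protocol Alice and Bob share a finite dimensional quantum state that does not depend on their inputs $x,y$.
\begin{enumerate}
\item Each player measures his or her part of the state, in a way that depends on that player's input. Alice obtains a classical outcome $s$ and Bob a classical outcome $t$.
\item Merlin is given $x,y,s,t$ and sends a classical proof of fixed length to Alice.
\item Alice, knowing $x$, $s$ and the proof, and Bob, knowing $y$ and $t$, run a deterministic classical protocol of fixed length. Its last bit says whether they accept.
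\end{enumerate}
The protocol computes $f$ if the probability that some proof is accepted is at least $2/3$ when $f(x,y)=1$, and at most $1/3$ when $f(x,y)=0$. Its cost is the length of the proof plus the length of the conversation. $AM^*(f)$ is the least cost of a protocol for $f$.
\end{Def}

If the state is a shared random string, this is the model AM of \cite{Kla11}, with complexity $AM(f)$. Merlin knows both inputs and all coins there, so showing him the outcomes gives him nothing more. As in that model, the shared resource and the challenge shown to Merlin are not charged. We will state how many EPR pairs we use.

\subsection{Local Reductions}

A \emph{local procedure} is a sequence of operations and measurements that Alice and Bob perform on their own parts of a shared state, without communication. A later step may depend on the same player's earlier outcomes. The whole procedure is then a single measurement on each side.

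\begin{Def}
A function $f$ \emph{reduces} to a function $g$ with error $\epsilon$ if some local procedure, on every input $x,y$, gives Alice a string $a$ and Bob a string $b$ such that $g(a,b)=f(x,y)$ with probability at least $1-\epsilon$.
\end{Def}

Reductions can be composed, using fresh entanglement for each, and their errors add. Classical AM-protocols are distributions over unions of rectangles (see \cite{GPW16}). The next lemma is the same observation for $AM^*$.

\begin{Lem}\label{normal}
\begin{enumerate}
\item If $f$ reduces to $\Int_S$ with error $1/3$, then $AM^*(f)\le 2\lceil\log S\rceil+2$.
\item If $AM^*(f)\le c$, then $f$ reduces to $\Int_{2^c}$ with error $1/3$.
\end{enumerate}
\end{Lem}

\begin{Proof}
For the first part, Merlin names a position $i$. Alice sends $i$ and $a_i$ to Bob, who answers $a_ib_i$.

For the second part, take as positions the pairs consisting of a proof and an accepting conversation. After the measurement each player marks the pairs that are consistent with his or her own messages. Some proof is accepted iff some pair is marked by both.
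\end{Proof}

\subsection{Coincidences}

Apart from Section 3, the following measurement is our only use of quantum mechanics.

\begin{Lem}\label{click}
Let $B>0$, $0<\theta\le1$, and let $D\ge d$ be a power of two. Suppose Alice knows $u\in\mathbb R^d$ and Bob knows $v\in\mathbb R^d$, with $\|u\|^2,\|v\|^2\le B$. A local procedure using $\log D$ EPR pairs gives them bits $\alpha,\beta$ with
\[
\Pr[\alpha=1]\le\frac1D,\qquad \Pr[\beta=1]\le\frac1D,\qquad \Pr[\alpha=\beta=1]=\frac{\theta\ip uv^2}{B^2D}.
\]
\end{Lem}

\begin{Proof}
Pad the vectors with zeros to length $D$. The matrices $P=\theta uu^T/B$ and $Q=vv^T/B$ lie between $0$ and $I$ and have trace at most 1. Alice performs the measurement $\{P,I-P\}$ and Bob the measurement $\{Q,I-Q\}$, and each outputs 1 on the first outcome. On the state $D^{-1/2}\sum_i\ket i\ket i$ the three probabilities are $\mathrm{Tr}(P)/D$, $\mathrm{Tr}(Q)/D$ and $\mathrm{Tr}(PQ^T)/D$.
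\end{Proof}

\section{Every Function Reduces to Inner Product}

In this section we show that any function can be written, after local measurements, as an affine function of $y$ known to Alice plus an affine function of $x$ known to Bob.

\begin{Thm}\label{universal}
Let $f:\F^n\times\F^n\to\F$ be arbitrary. A local procedure using $4^n+2n+1$ EPR pairs gives Alice $(\alpha_0,\alpha)\in\F\times\F^n$ and Bob $(\beta_0,\beta)\in\F\times\F^n$ such that, with probability 1,
\begin{equation}\label{share}
f(x,y)=\alpha_0+\alpha\cdot y+\beta_0+\beta\cdot x .
\end{equation}
In particular $f$ reduces to $\IP_{2n+2}$ with error $0$.
\end{Thm}

The idea is to express $f$ as a commutator. We use a register holding a table, together with one operation that flips an entry of the table and another that applies a phase. They commute up to the sign $(-1)^{f(x,y)}$, although each of them depends only on one additive share of $x$ and one of $y$.

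\bigskip
\begin{Proof}
A \emph{table} is a function $T:\F^n\times\F^n\to\F$, stored in $4^n$ bits. Let $\delta_{s,t}$ be the table with a single 1, at position $(s,t)$. All additions below are over $\F$. Define
\[
h_T(p,q)=\sum_{s,t\in\F^n}T(s,t)\,f(s+p,\,t+q).
\]
Then
\begin{equation}\label{comm}
h_{T+\delta_{s,t}}(p,q)=h_T(p,q)+f(s+p,\,t+q).
\end{equation}

Each player has basis states $\ket\omega=\ket{e,p,q,T}$, with $e\in\F$, $p,q\in\F^n$, and $T$ a table. Up to normalization the shared state is $\sum_\omega\ket\omega\ket\omega$. Alice applies $U_x$ and Bob applies $V_y$, where
\begin{align*}
U_x\ket{0,p,q,T}&=(-1)^{h_T(p+x,\,q)}\;\ket{0,q}\,\ket{p,\;T},\\
U_x\ket{1,p,q,T}&=\ket{1,q}\,\ket{p+x,\;T+\delta_{p+x,\,q}},\\[1mm]
V_y\ket{0,p,q,T}&=\ket{0,p}\,\ket{q+y,\;T+\delta_{p,\,q+y}},\\
V_y\ket{1,p,q,T}&=(-1)^{h_T(p,\,q+y)}\;\ket{1,p}\,\ket{q,\;T}.
\end{align*}
In each line $p,q,T$ can be recovered from the right hand side. So both maps permute the basis up to signs, and are unitary. We call the first $n+1$ qubits of the result the player's \emph{pointer}. Each player applies a Hadamard gate to every qubit of the pointer and measures the pointer. The outcomes are $(\alpha_0,\alpha)$ and $(\beta_0,\beta)$.

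For the analysis fix $x,y$, and match
\[
\omega=(0,p,q,T)\quad\mbox{with}\quad\omega'=(1,\,p+x,\,q+y,\,T'),\qquad T'=T+\delta_{p,\,q+y}.
\]
This is a bijection between the basis states with $e=0$ and those with $e=1$. Substituting into the definitions gives
\begin{align*}
U_x\ket\omega&=(-1)^{h_T(p+x,q)}\ket{0,q}\ket{p,T}, & V_y\ket\omega&=\ket{0,p}\ket{q+y,T'},\\
U_x\ket{\omega'}&=\ket{1,q+y}\ket{p,T}, & V_y\ket{\omega'}&=(-1)^{h_{T'}(p+x,q)}\ket{1,p+x}\ket{q+y,T'}.
\end{align*}
Outside the pointers, $\omega$ and $\omega'$ lead to the same basis state for Alice, and also for Bob. By (\ref{comm}),
\[
h_{T'}(p+x,q)=h_T(p+x,q)+f(x,y).
\]
Hence $(U_x\otimes V_y)(\ket\omega\ket\omega+\ket{\omega'}\ket{\omega'})$ is, up to sign, the tensor product of a basis state outside the pointers with the pointer state
\[
\ket{0,q}\ket{0,p}+(-1)^{f(x,y)}\ket{1,q+y}\ket{1,p+x}.
\]
After the Hadamard gates, the amplitude of $\ket{\alpha_0,\alpha}\ket{\beta_0,\beta}$ in this state is proportional to
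\[
1+(-1)^{f(x,y)+\alpha_0+\alpha\cdot y+\beta_0+\beta\cdot x}.
\]
This vanishes unless (\ref{share}) holds. The whole state is a sum over matched pairs, so outcomes violating (\ref{share}) have probability 0.

For the last claim, Alice outputs $(\alpha_0,\alpha,1,x)$ and Bob outputs $(1,y,\beta_0,\beta)$.
\end{Proof}

\section{From Inner Product to Disjointness}

In this section we replace the parity of the number of common elements by the existence of a common element. Combined with Theorem \ref{universal} this gives our main result.

\begin{Thm}\label{todisj}
For $m\ge3$, $\IP_m$ reduces to $\Int_S$ and to $\Disj_S$ with error $1/7$, where $S=m^{O(\log m)}$. The reductions use $m^{O(\log m)}$ EPR pairs.
\end{Thm}

\subsection{Integer Representations}

We keep track of two quantities, the length of the players' vectors and the typical size of their inner product.

\begin{Def}
Let $M$ be a positive integer and $\sigma>0$. An \emph{$(M,\sigma)$-representation} of $f$ is a local procedure that gives Alice a vector $u\in\mathbb Z^{M^2}$ and Bob a vector $v\in\mathbb Z^{M^2}$ such that for all inputs $x,y$:
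\begin{enumerate}
\item $\|u\|^2,\|v\|^2\le M$ with probability 1;
\item $\ip uv\equiv f(x,y)\pmod 2$ with probability 1;
\item $\E[\ip uv^2]\le\sigma^2$.
\end{enumerate}
\end{Def}

The inputs themselves, padded with zeros, form an $(m,m)$-representation of $\IP_m$. The next lemma roughly takes the square root of $\sigma$ at the price of squaring $M$.

\begin{Lem}\label{shrink}
Let $3\le\sigma\le M$. An $(M,\sigma)$-representation of $f$ can be extended to a $(129M^2,\sqrt{3\sigma})$-representation of $f$, using $M^{O(1)}$ further EPR pairs.
\end{Lem}

\begin{Proof}
Let $u,v$ be the given vectors and $w=\ip uv$, so $|w|\le M$. Put $B=2M$. Let $D$ be the least power of two above $M^2$, so $D\le 2M^2$. Put $S=B^2D\le8M^4$.

The vectors $(u,\sqrt\sigma)$ and $(\pm v,\sqrt\sigma)$ have squared length at most $B$ and inner product $\sigma\pm w$. For each of the two signs the players apply Lemma \ref{click} to these vectors $S$ times, with $\theta=1/(8\sigma)$ and fresh EPR pairs. Alice obtains strings $\alpha^+,\alpha^-\in\{0,1\}^S$, and Bob obtains strings $\beta^+,\beta^-$. Let $K_\pm=\ip{\alpha^\pm}{\beta^\pm}$.

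Conditioned on $u,v$, the counts $K_+$ and $K_-$ are independent and binomial, with means $(\sigma\pm w)^2/(8\sigma)$. Set
\[
\tilde w=w-2K_++2K_-.
\]
Its conditional mean is
\[
w-\frac{(\sigma+w)^2-(\sigma-w)^2}{4\sigma}=0.
\]
The variance of a binomial variable is at most its mean. Hence
\[
\E[\tilde w^2\mid u,v]\le4\cdot\frac{(\sigma+w)^2+(\sigma-w)^2}{8\sigma}=\sigma+\frac{w^2}{\sigma}.
\]
Averaging over $u,v$ gives $\E[\tilde w^2]\le2\sigma$.

It remains to control the lengths. Conditioned on $u,v$, the Hamming weight of each of the four strings is binomial with mean at most $S/D=B^2$. It reaches $R=4B^2$ with probability at most
\[
\binom SR D^{-R}\le\left(\frac{eS}{RD}\right)^{R}=\left(\frac e4\right)^{4B^2}\le4^{-B^2}.
\]
Each player replaces any of his or her strings that has weight above $R$ by the zero string. After this they output
\[
u'=(u,\ \alpha^+,\ \alpha^-),\qquad v'=(v,\ -2\beta^+,\ 2\beta^-).
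\]
These integer vectors have at most $17M^4$ coordinates, and we pad them to $(129M^2)^2$ coordinates. Their squared lengths are at most $M+8R=M+128M^2\le129M^2$. The inner product $w'=\ip{u'}{v'}$ always has the parity of $w$, and $|w'|\le M+2R\le9B^2$. It equals $\tilde w$ unless some string was replaced. Since $B\ge6$,
\[
\E[w'^2]\le2\sigma+81B^4\cdot4\cdot4^{-B^2}\le2\sigma+1\le3\sigma.
\]
The step uses $2S\log D=M^{O(1)}$ EPR pairs.
\end{Proof}

\subsection{The Reduction}

\begin{Proof}[Proof of Theorem \ref{todisj}.]
Start with the $(m,m)$-representation of $\IP_m$ and apply Lemma \ref{shrink} repeatedly. After $k$ steps the parameters satisfy
\[
129M_k=(129m)^{2^k},\qquad\sigma_k=3\,(m/3)^{2^{-k}}.
\]
Thus $3\le\sigma_k\le m\le M_k$ throughout, as the lemma requires. Take $k=\lceil\log\log m\rceil$, so that $\log m\le2^k\le2\log m$. Then $\sigma_k\le6$ and $M:=M_k=m^{O(\log m)}$.

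Let $u,v$ be the resulting vectors and $w=\ip uv$. Define
\[
\hat u=\bigotimes_{j=-10}^{10}(u,1),\qquad \hat v=\bigotimes_{j=-10}^{10}(v,-2j),\qquad\mbox{so that}\qquad\ip{\hat u}{\hat v}=\prod_{j=-10}^{10}(w-2j).
\]
Both vectors have squared length at most $B=(M+400)^{21}$ and dimension $(M^2+1)^{21}$. Let $D$ be the least power of two that is at least this dimension. The players apply Lemma \ref{click} to $\hat u,\hat v$ with $\theta=1$, independently $S=2B^2D$ times. They output the two resulting strings of $S$ bits.

If $\IP_m$ has value 1, then $w$ is odd, so $|\ip{\hat u}{\hat v}|\ge1$. The strings are then disjoint with probability at most
\[
\left(1-\frac1{B^2D}\right)^S\le e^{-2}<\frac17.
\]
If $\IP_m$ has value 0, then $w$ is even. By Markov's inequality for $w^2$, we have $|w|\le20$ except with probability at most $36/400<1/7$. In that case $\ip{\hat u}{\hat v}=0$, and the strings are disjoint with certainty.

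This is a reduction to $\Int_S$. Both $S$ and the total number of EPR pairs are $M^{O(1)}=m^{O(\log m)}$. For the reduction to $\Disj_S$, the players first append a 1 to both inputs, which negates the inner product.
\end{Proof}

\subsection{The $AM^*$-complexity of an Arbitrary Function}

\begin{Thm}\label{main}
There is an absolute constant $C$ such that for all $n\ge2$ and all total or partial functions $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$,
\[
AM^*(f)\le C\log^2n.
\]
The protocol uses $4^n+n^{O(\log n)}$ EPR pairs. Moreover, $f$ reduces with error $1/7$ both to $\Int_S$ and to $\Disj_S$, where $S=n^{O(\log n)}$.
\end{Thm}

\begin{Proof}
Extend $f$ to a total function. Compose Theorem \ref{universal} with Theorem \ref{todisj} for $m=2n+2$, and apply the first part of Lemma \ref{normal}.
\end{Proof}

For a communication complexity class $\mathcal C$, let $\mathcal C^*$ consist of the families of functions that reduce with error $1/3$ to a member of $\mathcal C$ with inputs of length $2^{(\log n)^{O(1)}}$. In other words, the provers act after the measurement. By Lemma \ref{normal}, $\mathrm{NP}^*$ is the class of families with polylogarithmic $AM^*$-complexity. Since $\Int$ is in NP and $\Disj$ is in co-NP, we obtain the following.

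\begin{Cor}
The classes $\mathrm{NP}^*$, $\mathrm{co\mbox{-}NP}^*$, and $\Sigma_k^*$, $\Pi_k^*$ for all $k\ge1$, coincide. Each contains every family of Boolean functions.
\end{Cor}

\section{Protocols with Less Entanglement}

The table in Theorem \ref{universal} has exponential size. In this section we avoid it for functions with shallow formulas.

\begin{Def}
A \emph{bipartite formula} consists of binary AND gates and negations. Each leaf is an arbitrary Boolean function of $x$ alone or of $y$ alone. Its \emph{depth} is the largest number of AND gates on a path from a leaf to the root.
\end{Def}

The communication version of PSPACE \cite{BFS86} consists of the functions with such formulas of polylogarithmic depth. It contains the polynomial hierarchy and all functions in NC.

\begin{Thm}\label{formula}
If $f$ has a bipartite formula of depth $d\ge1$, then $f$ has an $AM^*$-protocol of cost $O(d^2)$ that uses $2^{O(d^2)}$ EPR pairs.
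\end{Thm}

\begin{Proof}
We show by induction that a subformula of depth $k$ reduces to $\IP_{6^k}$ with error 0. A leaf, negated or not, is the product of one player's bit with the constant 1.

Suppose the two inputs of an AND gate have the values $a\cdot b$ and $a'\cdot b'$. Here Alice holds $a,a'$, Bob holds $b,b'$, and after padding all four strings have length $m$. The value of the gate is $\sum_{i,j}a_ia'_jb_ib'_j$. For each pair $i,j$ the players apply Theorem \ref{universal} with $n=2$ to the AND of four bits, on the inputs $(a_i,a'_j)$ and $(b_i,b'_j)$. This takes 21 EPR pairs and gives
\[
a_ia'_jb_ib'_j=\alpha_0^{ij}+\alpha_1^{ij}b_i+\alpha_2^{ij}b'_j+\beta_0^{ij}+\beta_1^{ij}a_i+\beta_2^{ij}a'_j .
\]
Summing over $i,j$, the value of the gate is
\[
\sum_{i,j}\alpha_0^{ij}+\sum_i\Big(\sum_j\alpha_1^{ij}\Big)b_i+\sum_j\Big(\sum_i\alpha_2^{ij}\Big)b'_j
+\sum_{i,j}\beta_0^{ij}+\sum_ia_i\Big(\sum_j\beta_1^{ij}\Big)+\sum_ja'_j\Big(\sum_i\beta_2^{ij}\Big).
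\]
This is an inner product of length $4m+2\le6m$ between a string known to Alice and a string known to Bob. To negate it, Alice flips the bit $\sum_{i,j}\alpha_0^{ij}$. This completes the induction.

There are fewer than $2^d$ gates, and each uses at most $21\cdot36^d$ EPR pairs. Now apply Theorem \ref{todisj} with $m=6^d$, followed by Lemma \ref{normal}.
\end{Proof}

\begin{Cor}
Every function in the communication version of PSPACE has an $AM^*$-protocol of polylogarithmic cost with quasipolynomially many EPR pairs.
\end{Cor}

\section{$AM^*$- vs.\ AM- and MA-communication}

In this section we show that Theorem \ref{main} is not far from optimal, and that it depends both on the entanglement and on the order of measurement and proof. The arguments are standard. Let $MA^*(f)$ be the least cost of a protocol in which Merlin first sends a classical proof, after which Alice and Bob run a bounded error protocol with shared entanglement. We use two known results, from \cite{CDNT98} and \cite{LS09} respectively.

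\begin{Fact}\label{cdnt}
A protocol for $\IP_n$ with error $1/3$, shared entanglement and no prover needs $\Omega(n)$ bits of communication.
\end{Fact}

\begin{Fact}\label{ls}
The matrix of acceptance probabilities of a protocol with shared entanglement and $c\ge1$ bits of communication can be written as $\sum_Ru_R1_R$, where $R$ ranges over rectangles and $\sum_R|u_R|\le2^{O(c)}$.
\end{Fact}

\begin{Thm}\label{lower}
\begin{enumerate}
\item $AM^*(\IP_n)\ge\log n-O(1)$.
\item All but a $o(1)$ fraction of the functions $f:\{0,1\}^n\times\{0,1\}^n\to\{0,1\}$ have $AM(f)>n-5$.
\item $MA^*(\IP_n)=\Omega(\sqrt n)$.
\end{enumerate}
\end{Thm}

\begin{Proof}
\begin{enumerate}
\item If $AM^*(\IP_n)=c$, then $\IP_n$ reduces to $\Int_{2^c}$ by Lemma \ref{normal}. Alice can send her whole string to Bob, so $2^c=\Omega(n)$ by Fact \ref{cdnt}.

\item Suppose $AM(f)\le n-5$. For each value of the coins the accepted inputs form a union of at most $2^{n-5}$ rectangles. By averaging, one such union agrees with $f$ on at least $2/3$ of the inputs. There are at most $2^{4^n/16}$ such unions. By Hoeffding's inequality, a random $f$ agrees this well with a fixed one with probability at most $e^{-4^n/18}$. The product of the two bounds tends to 0.

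\item We follow the argument of \cite{Kla11}. Let the proof have $a$ bits and the conversation $c$ bits. Repeat the verification $O(a+1)$ times with fresh entanglement and take the majority, so that the error is at most $2^{-a-4}$. Let $P$ be the sum, over all proofs, of the matrices of acceptance probabilities. Then $P\ge15/16$ on 1-inputs and $P\le1/16$ on 0-inputs. At least a quarter of all inputs are 1-inputs, so
\[
\Big|\sum_{x,y}(-1)^{x\cdot y}P(x,y)\Big|\ge4^n/8.
\]
By Lindsey's lemma the sum of $(-1)^{x\cdot y}$ over any rectangle is at most $2^{3n/2}$ in absolute value. By Fact \ref{ls} the left hand side is therefore at most $2^{O((a+1)(c+1))}\cdot2^{3n/2}$. Hence $a+c=\Omega(\sqrt n)$.
\end{enumerate}
\end{Proof}

So entanglement lowers the AM-complexity of almost every function from $n-O(1)$ to $O(\log^2n)$. For an explicit separation we quote \cite[Theorem 1.4]{KT26}, as reported in \cite{Wun26}, and \cite[Corollary 1.4]{CQW26}. These results are not used in any of our other proofs.

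\begin{Fact}
$AM(\IP_n)=\Omega(\sqrt n)$, and $\IP$ is not in the communication polynomial hierarchy.
\end{Fact}

\begin{Cor}
The total function $\IP_n$ has an $AM^*$-protocol of cost $O(\log^2n)$ with $n^{O(\log n)}$ EPR pairs, although $AM(\IP_n)$ and $MA^*(\IP_n)$ are $\Omega(\sqrt n)$ and $\IP$ lies outside the polynomial hierarchy.
\end{Cor}

\section{Perfect Completeness}

A protocol has \emph{perfect completeness} if on every 1-input an accepted proof exists with probability 1. The protocol of Theorem \ref{main} does not have this property, and we do not know whether it can be achieved. A negative answer, even for a non-explicit function, would have a consequence for classical protocols.

\begin{Thm}
Suppose $\Disj$ has classical AM-protocols of polylogarithmic cost with perfect completeness. Then every family of Boolean functions has $AM^*$-protocols of polylogarithmic cost with perfect completeness.
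\end{Thm}

\begin{Proof}
By Theorem \ref{universal} the players obtain $a,b\in\{0,1\}^m$, with $m=2n+2$, such that the integer $w=\ip ab$ is odd iff $f(x,y)=1$. Put $B=m^2+m$, and let $D$ be the least power of two above $m$.

For each odd $k\le m$ the players apply Lemma \ref{click} to the vectors $(a,1)$ and $(b,-k)$, with $\theta=1$, a total of $\lceil B^2D\ln(6m)\rceil$ times. This gives an instance of $\Disj$ of polynomial size. Its strings are always disjoint if $w=k$. Otherwise they are disjoint with probability at most $1/(6m)$.

Repeating the assumed protocol $O(\log m)$ times, and accepting only if all repetitions accept, lowers its soundness error to $1/(6m)$ and keeps perfect completeness. Its coins are obtained by measuring further EPR pairs. Merlin names an odd $k$, which Alice passes on to Bob, and proves that the $k$th instance is disjoint.

If $f(x,y)=1$, he always succeeds with $k=w$. If $f(x,y)=0$, each $k$ allows him to succeed with probability at most $1/(3m)$. So an accepted proof exists with probability at most $1/3$.
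\end{Proof}

It also remains open whether $O(\log n)$ bits suffice in Theorem \ref{main}, and whether quasipolynomially many EPR pairs suffice for all functions.

\end{document}
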